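\documentclass[DIV=13]{scrartcl}

\usepackage{amssymb, amsthm, mathtools}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\ee}{{\mathbb{E}}}
\newcommand{\er}{{\mathbf{E}}}
\newcommand{\pp}{{\mathbb{P}}}
\newcommand{\qq}{{\mathbb{Q}}}
\newcommand{\oh}{{\mathcal{O}}}
\newcommand{\im}{{\operatorname{Im}\,}}
\newcommand{\re}{{\operatorname{Re}\,}}
\newcommand{\tr}{{\operatorname{Tr}\,}}
\newcommand{\ent}{{\operatorname{Ent}}}
\newcommand{\lmax}{{\lambda_{\max}}}
\newcommand{\mean}[1]{{\langle #1\rangle}}
\newcommand{\beq}[1]{\begin{equation} \label{#1}}
\newcommand{\eeq}{\end{equation}}

\begin{document}
\title{\raggedright The left tail of the largest eigenvalue of Wigner matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
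\maketitle
\minisec{Abstract} We prove that the largest eigenvalue of a sub-Gaussian Wigner matrix lies below $2 - sN^{-2/3}$ with probability $\exp(-(1+o(1))\beta s^3/24)$ in the whole range $1 \ll s \ll N^{2/3}$. The entries may be discrete or skewed. The proof starts from random characteristics that follow the sequence of minors.
\bigskip

\section{Introduction}
The largest eigenvalue $\lmax$ of an $N \times N$ Wigner matrix fluctuates around $2$ on the scale $N^{-2/3}$. Tracy and Widom~\cite{TW} found the limiting distribution function $F_\beta$ for the Gaussian ensembles, and its universality is now well understood~\cite{Sos,EYY,LY}. The left tail of this law is very thin~\cite{RRV}:
\beq{eq:twtail} \log F_\beta(-s) \sim -\frac{\beta s^3}{24}, \qquad s \to \infty. \eeq
The cubic exponent reflects a collective effect, since the event $\lmax \le 2 - sN^{-2/3}$ displaces about $s^{3/2}$ eigenvalues. Convergence in distribution gives no quantitative information on such events once $s$ grows with $N$. Whether~\eqref{eq:twtail} governs them at finite $N$ is a long-standing question, surveyed in~\cite{Led}.

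For the Gaussian ensembles one can use the Coulomb gas or a tridiagonal model. These yield bounds of the order $e^{-cs^3}$~\cite{LR} and the rate function when $s$ is proportional to $N^{2/3}$~\cite{BG,DM}; see also the recent work~\cite{WZ}. The cubic vanishing of that rate function at the edge is known as a third order phase transition~\cite{MS}. For general entries there are precise results on the right tail~\cite{FS,GH,CDG}, but the left tail is much less understood. To our knowledge, the best result with the sharp constant is that of Erd\H{o}s and Xu~\cite{EX}, who reached $s = \oh((\log N)^{1/3})$ by Green function comparison. In that range the probabilities are still polynomial in $N$. At macroscopic distances, concentration of measure~\cite{GZ} gives an upper bound $e^{-cN^2}$ with an unspecified constant.

Here we settle the question on all scales between these two regimes, for the following matrices.

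\begin{assumption}\label{assump} The matrix $H = (h_{ij}/\sqrt{N})$ is real symmetric ($\beta = 1$) or complex Hermitian ($\beta = 2$). The variables $(h_{ij})_{i \le j}$ are independent, centered and sub-Gaussian, with one fixed law on the diagonal and one fixed law above it. We have $\ee |h_{12}|^2 = 1$. If $\beta = 2$, then $\re h_{12}$ and $\im h_{12}$ are independent with equal variances.
\end{assumption}

No density, symmetry or moment matching is required. In particular, Rademacher matrices and the centered, normalized adjacency matrices of dense Erd\H{o}s-R\'enyi graphs are included.

\begin{theorem}\label{thm:main} If $s = s_N \to \infty$ and $sN^{-2/3} \to 0$, then
\[ \lim_{N \to \infty} \frac{1}{s^3} \log \pp\left(\lmax(H) \le 2 - sN^{-2/3}\right) = -\frac{\beta}{24}. \]
\end{theorem}

Neither condition on $s$ can be dropped, even for Gaussian entries. A diagonal argument turns the theorem into
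\[ \lim_{\delta \downarrow 0} \, \limsup_{N \to \infty} \left| \frac{1}{\delta^3 N^2} \log \pp(\lmax(H) \le 2 - \delta) + \frac{\beta}{24} \right| = 0, \]
so the third order transition is universal, including its coefficient. We make no claim about the exact rate at a fixed $\delta > 0$.

Our starting point is the idea of von Soosten and Warzel~\cite{vSW}, which builds on their Gaussian work~\cite{vSW0}. They realize a non-Gaussian Wigner matrix as the endpoint of a matrix martingale, and move the spectral parameter along a random curve that cancels the drift of the resolvent. Their martingale is a diffusion that needs a smooth positive density, and their application is the local law in the bulk. We use the martingale that reveals one row at a time, which exists for every entry law. Following two characteristics together, we obtain Gaussian tails at the edge with no logarithmic loss. This gives the upper bound $Ce^{-cs^3}$ for the probability in Theorem~\ref{thm:main}. More importantly, it gives resolvent estimates that survive a change of measure of size $e^{Cs^3}$.

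To find the constant, we tilt the law of $H$ by a smooth version of $\lmax$ and derive a self-consistent equation under the tilted law, in the spirit of Johansson's treatment of log-gases~\cite{Joh}. The smooth maximum is the barrier of Batson, Spielman and Srivastava~\cite{BSS} in the variational form of~\cite{ALO}; such barriers were applied to random matrices in~\cite{SV,CT}. The tilt may act very strongly on a few eigenvectors, so it cannot be treated by a Taylor expansion. We identify its effect by matching upper and lower bounds on the entropy of a single row.

Throughout, $\|\cdot\|$ is the operator norm, $\|\cdot\|_2$ is the Hilbert-Schmidt norm, and $\ent(Q|P)$ is the relative entropy. Constants may depend on the entry laws. If $x$ consists of off-diagonal entries of a column of $\sqrt{N}H$, we write $[B] = x^*Bx - \tr B$. The Hanson-Wright inequality~\cite{RV} states that
\beq{eq:hw} \pp\left(|[B]| > C(\|B\|_2 \sqrt{u} + \|B\| u)\right) \le Ce^{-u}. \eeq
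We will also use the standard fact that a centered real variable with $\pp(|W| > \sigma\sqrt{u} + \kappa u) \le Ce^{-u}$ for all $u > 0$, where $\kappa \le \sigma$, satisfies
\beq{eq:mgf} \log \ee\, e^{\lambda W} \le C\lambda^2\sigma^2, \qquad |\lambda| \le c/\kappa. \eeq
From edge universality we need only that $N^{2/3}(\lmax(H) - 2)$ is tight~\cite{LY}.

Section~\ref{sec:char} contains the analysis of the characteristics, and Section~\ref{sec:quad} estimates Laplace transforms of quadratic forms. We introduce the tilted ensemble in Section~\ref{sec:tilt} and derive its self-consistent equation in Section~\ref{sec:sce}. Theorem~\ref{thm:main} follows in Section~\ref{sec:proof}.

\section{Random characteristics at the edge}\label{sec:char}
Let $H_n$ be the upper left $n \times n$ block of $H$. Padded with zeros, these blocks form a martingale. We set $G_n(z) = (H_n - z)^{-1}$ and $m_n(z) = N^{-1}\tr G_n(z)$, with $m_0 = 0$.

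\begin{theorem}\label{thm:apriori} There are constants $c, C > 0$ such that, for $CN^{-1/3} \le \varepsilon \le c$, the following holds with probability at least $1 - \exp(-cN^2\varepsilon^6)$. The matrix $H$ has at least two eigenvalues above $2 - C\varepsilon^2$, and
\[ |1 + m_N(2 + i\varepsilon^2)| \le C\varepsilon. \]
\end{theorem}

The characteristic started at $z_0 = \omega$ is defined by
\[ \omega_n = z_n + m_n(z_n), \qquad z_{n+1} = z_n + \frac{1}{N\omega_n}. \]
We will see that $\omega_n$ is nearly a martingale. We run two characteristics, started at
\[ \omega = 1 + (1+i)\varepsilon, \qquad \omega' = 1 + (2+i)\varepsilon, \]
and mark the quantities belonging to the second one with a prime. For a small constant $\alpha > 0$, let
\[ \ell_n = 1 - n/N + \varepsilon, \qquad r_n = \alpha\varepsilon(\varepsilon/\ell_n)^{5/4}, \]
and stop at the first time $\tau$ at which $|\omega_n - \omega| > r_n$ or $|\omega_n' - \omega'| > r_n$. The second curve gives access to
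\[ \Xi_n = \frac{1}{N}\|G_n(z_n)^* - G_n(z_n')\|_2^2, \]
which controls the quadratic variation.

\begin{lemma}\label{thm:twocurves} If $\alpha$ and $\varepsilon$ are small enough, then for $n < \tau$ both characteristics satisfy
\beq{eq:gbounds} \im z_n \asymp \varepsilon\ell_n, \qquad \frac{1}{N}\|G_n(z_n)\|_2^2 \le \frac{C}{\ell_n}, \qquad \frac{1}{N}\|G_n(z_n)^2\|_2^2 \le \frac{C}{\varepsilon\ell_n^4}. \eeq
If $\tau > N$, then also $N^{-1}\|G_N(z_N)^2\|_2^2 \geq c\varepsilon^{-5}$.
\end{lemma}
\begin{proof}
Write $t = n/N$. Since $N^{-1}\sum_j r_j \le C\alpha\varepsilon^2$, we have
\beq{eq:position} z_n = \omega + t/\omega + \oh(\alpha\varepsilon^2), \eeq
and likewise for $z_n'$. Hence $\im z_n$, $\im z_n'$ and $|z_n - z_n'|$ are all comparable to $\varepsilon\ell_n$. The second bound in~\eqref{eq:gbounds} follows from $\im m_n(z_n) \le \im \omega_n \le 2\varepsilon$. Moreover, $|\lambda - z_n| \asymp |\lambda - z_n'|$ for real $\lambda$, so the resolvent identity gives
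\[ \Xi_n \asymp (\varepsilon\ell_n)^2 N^{-1}\|G_n(z_n)^2\|_2^2, \]
and the same holds with $z_n'$. On the other hand, expanding the square and using~\eqref{eq:position},
\begin{align*} \Xi_n &= \frac{\im \omega_n}{\im z_n} + \frac{\im \omega_n'}{\im z_n'} - 2\,\re \frac{\omega_n - \omega_n'}{z_n - z_n'} \\
&= \frac{1}{1 - t/|\omega|^2} + \frac{1}{1 - t/|\omega'|^2} - 2\,\re\frac{1}{1 - t/(\omega\omega')} + \oh\left(\frac{\alpha\varepsilon}{\ell_n^2}\right). \end{align*}
The three denominators have size $\ell_n$ and differ by $\oh(\varepsilon)$, so $\Xi_n \le C\varepsilon/\ell_n^2$. At $t = 1$ we get
\[ \varepsilon\,\Xi_N = \tfrac12 + \tfrac14 - \tfrac{6}{13} + \oh(\alpha + \varepsilon) \geq \tfrac14. \qedhere \]
\end{proof}

From now on $\alpha$ is fixed.

\begin{lemma}\label{thm:stop} If $N\varepsilon^3$ is large enough, then $\pp(\tau \le N) \le \exp(-cN^2\varepsilon^6)$.
\end{lemma}
\begin{proof}
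Let $n < \tau \wedge N$ and condition on $H_n$. Write $\ell = \ell_n$, $G = G_n(z_{n+1})$, and let $x = (h_{j,n+1})_{j \le n}$. Since $|z_{n+1} - z_n| \le C/N \ll \varepsilon^2$, the bounds~\eqref{eq:gbounds} hold on the segment from $z_n$ to $z_{n+1}$. Put
\[ \tilde\omega = z_{n+1} + m_n(z_{n+1}), \quad p = 1 + \frac{\tr G^2}{N}, \quad \xi_1 = \frac{[G]}{N} - H_{n+1,n+1}, \quad \xi_2 = \frac{[G^2]}{N}. \]
The Schur complement formula gives
\[ \omega_{n+1} = \tilde\omega - \frac{1}{N}\,\frac{p + \xi_2}{\tilde\omega + \xi_1}. \]
By~\eqref{eq:gbounds}, $|p| \le C/\ell$ and $|\partial_z^2 m_n| \le C\varepsilon^{-1/2}\ell^{-5/2}$. The first order Taylor term of $\tilde\omega - \omega_n$ is $p/(N\omega_n)$, and it cancels the drift:
\beq{eq:increment} \omega_{n+1} - \omega_n = -\frac{W_n}{N} + \oh\left(N^{-2}\varepsilon^{-1/2}\ell^{-5/2}\right), \qquad W_n = \frac{p + \xi_2}{\tilde\omega + \xi_1} - \frac{p}{\tilde\omega} = \frac{\xi_2 - p\xi_1/\tilde\omega}{\tilde\omega + \xi_1}. \eeq

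We claim that the conditional law of $W_n$ satisfies
\beq{eq:wtail} \pp_n\left(|W_n| > C(\sigma_n\sqrt{u} + \kappa_n u)\right) \le Ce^{-u}, \qquad \sigma_n^2 = \frac{1}{N\varepsilon\ell^4}, \quad \kappa_n = \frac{1}{N\varepsilon^2\ell^2} \le \sigma_n. \eeq
The numerator $\xi_2 - p\xi_1/\tilde\omega$ obeys this bound by~\eqref{eq:hw} and~\eqref{eq:gbounds}, which also give $\pp_n(|\xi_1| > 1/2) \le Ce^{-cN\varepsilon\ell}$. This proves the claim for $u \le cN\varepsilon\ell$. For larger $u$ the event in~\eqref{eq:wtail} is empty, because
\[ |p + \xi_2| \le 1 + \frac{|Gx|^2}{N} = \frac{\im(\tilde\omega + \xi_1)}{\im z_{n+1}} \]
implies $|W_n| \le C/(\varepsilon\ell)$.

The numerator is centered, so $\tilde\omega\,\ee_n W_n = -\ee_n \xi_1W_n$. The Cauchy-Schwarz inequality yields $|\ee_n W_n| \le CN^{-1}\varepsilon^{-1/2}\ell^{-5/2}$. Up to a time $n \le \tau$, these means and the errors in~\eqref{eq:increment} thus contribute at most
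\[ CN^{-1}\varepsilon^{-1/2}\ell_n^{-3/2} \le \frac{C r_n}{N\varepsilon^3} \le \frac{r_n}{2} \]
to $\omega_n - \omega$.

It remains to bound the martingale $M_n = \sum_{j < n \wedge \tau}(W_j - \ee_j W_j)$. Consider the times with $\ell_n \in [L, 2L)$, where $L = 2^a\varepsilon$ and $a \geq 0$ is an integer. Let $r = \alpha\varepsilon(\varepsilon/L)^{5/4}$. All earlier steps have $\kappa_j \le (N\varepsilon^2L^2)^{-1}$, and their $\sigma_j^2$ sum to at most $C/(\varepsilon L^3)$. We may therefore use~\eqref{eq:mgf} with $\lambda = cNr\varepsilon L^3 \le cN\varepsilon^3L^2$ for the real and imaginary parts. By the maximal inequality for the exponential supermartingale, the probability that $|M_n| > Nr_n/2$ at one of these times is at most
\[ 4\exp(-cN^2r^2\varepsilon L^3) \le 4\exp(-cN^2\varepsilon^6\, 2^{a/2}). \]
We sum over $a$ and over the two characteristics.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:apriori}]
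Suppose that $\tau > N$. Then $z_N = 2 + 2i\varepsilon^2 + \oh(\alpha\varepsilon^2 + \varepsilon^3)$ by~\eqref{eq:position}, and $m_N(z_N) = \omega_N - z_N = -1 + \oh(\varepsilon)$. By~\eqref{eq:gbounds}, moving the spectral parameter to $2 + i\varepsilon^2$ changes $m_N$ by $\oh(\varepsilon)$.

The eigenvalues at distance more than $L\varepsilon^2$ from $z_N$ contribute at most $CL^{-2}\varepsilon^{-5}$ to $N^{-1}\|G_N(z_N)^2\|_2^2$. Each remaining eigenvalue contributes at most $C/(N\varepsilon^8)$. For a large constant $L$, the lower bound in Lemma~\ref{thm:twocurves} shows that at least $cN\varepsilon^3 \geq 2$ eigenvalues remain.
\end{proof}

\section{The Laplace transform of a quadratic form}\label{sec:quad}
The constant in Theorem~\ref{thm:main} is universal because a weak quadratic tilt of a row has the same cost as in the Gaussian case. Note that $B$ need not be small in the lower bound below.

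\begin{theorem}\label{thm:quad} For every $\alpha \in (0,1)$ there are $c_\alpha, C_\alpha > 0$ such that all Hermitian $D$ with $\|D\| \le c_\alpha$ and all $B \geq 0$ satisfy
\begin{align}
\beta \log \ee\, e^{-[D]} &\le (1+\alpha)\|D\|_2^2 + C_\alpha \sum_j D_{jj}^2, \label{eq:lapupper}\\
\beta \log \ee\, e^{-[B]} &\geq 2\,\tr BD - (1+\alpha)\|D\|_2^2 - \big(\alpha\|D\| + 2\max_j|D_{jj}|\big)\tr B. \label{eq:laplower}
\end{align}
\end{theorem}
\begin{proof}
If $\beta = 2$, we rewrite each form in the real vector $\sqrt{2}(\re x, \im x)$. This preserves traces and halves traces of products of two matrices, operator norms and diagonal entries. So we may assume that $\beta = 1$ and that $x$ has independent, centered, uniformly sub-Gaussian coordinates of variance one. We may also assume that $D$ has zero diagonal. For~\eqref{eq:laplower} this reduction is immediate. For~\eqref{eq:lapupper} it follows from H\"older's inequality, \eqref{eq:hw} and~\eqref{eq:mgf}.

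Fix a small $\gamma > 0$ and an integer $J \geq 1/\gamma$. Constants may depend on both, except in terms written $\oh(\gamma)$, and $\|D\|$ is small depending on both. We reveal the coordinates in $J$ rounds, according to independent uniform labels $l_j \in \{1, \dots, J\}$. Set
\[ T_{ij} = -\frac{2J}{J-1}D_{ij}\mathbf{1}\{l_j < l_i\}. \]
The average of $T$ over the labels is $-D$. For every choice of labels,
\[ \|T\| \le 4J\|D\|, \qquad \|T\|_2^2 \le (2 + \oh(\gamma))\|D\|_2^2. \]
We now fix the labels.

For~\eqref{eq:lapupper}, Jensen's inequality shows that it suffices to bound $\ee\, e^{x \cdot y}$, where $y = Tx$. Let $\Lambda_i(u) = \log \ee\, e^{ux_i}$, let $p = 1+\gamma$, and let $p'$ be the conjugate exponent. Since $y_i$ depends only on earlier rounds, $\exp\sum_i(px_iy_i - \Lambda_i(py_i))$ has mean one. For some $a > 0$ we have
\[ \Lambda_i(pu) \le p^3u^2/2 + C(|u| - a)_+^2. \]
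Two applications of H\"older's inequality give
\[ \log \ee\, e^{x\cdot y} \le \frac{1}{2p'}\log \ee\, e^{p^2p'|y|^2} + \frac{1}{2p'}\log \ee\, e^{CF(x)^2}, \qquad F(x)^2 = \sum_i(|y_i| - a)_+^2. \]
By~\eqref{eq:hw} and~\eqref{eq:mgf}, the first term is at most $(p^2/2 + C\|T\|^2)\|T\|_2^2$.

For the second term, let $Z$ be a standard Gaussian vector. If $L$ is a large constant, comparing tails gives $\ee(\pm x_i - u)_+ \le \ee(LZ_i - u)_+$ for all $u \geq 0$. Thus $x_i$ is dominated by $LZ_i$ in the convex order. As $e^{CF^2}$ is convex, we may replace $x$ by $LZ$ one coordinate at a time. Every $\tfrac12$-Lipschitz function $\phi$ satisfies $\log \ee\, e^{\phi(Z)^2} \le 2\,\ee\,\phi(Z)^2$ by~\cite{AMS}, and $F$ is $\|T\|$-Lipschitz. The second term is therefore at most
\[ C\,\ee F(LZ)^2 \le C\sum_i \ee (TZ)_i^4 \le C\|T\|^2\|T\|_2^2. \]
This proves~\eqref{eq:lapupper}.

For~\eqref{eq:laplower}, we construct a trial law $Q$ in the variational inequality
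\beq{eq:gibbs} \log \ee_P\, e^{-\Phi} \geq -\ee_Q\Phi - \ent(Q|P), \eeq
where $P = \bigotimes_i P_i$ is the law of $x$. Let $\xi$ have law $P$. By truncation, there are uniformly bounded functions $\psi_i$ with
\[ \ee\,\psi_i(\xi_i) = 0, \qquad \ee\,\xi_i\psi_i(\xi_i) = 1, \qquad \ee\,\psi_i(\xi_i)^2 \le 1+\gamma. \]
Choose $a > 0$ with $2a|\psi_i| \le \gamma$ and define
\[ \chi(u) = a\tanh(u/a), \qquad y_i = \sum_j T_{ij}\psi_j(\xi_j), \qquad u_i = \chi(y_i) - \ee\,\chi(y_i). \]
Given $\xi$, we sample the $x_i$ independently. We put $x_i = \xi_i$ with probability $1-\gamma$, and otherwise draw $x_i$ from the probability measure $(1 + u_i\psi_i/\gamma)P_i$. Let $Q$ be the resulting law of $x$.

Given all $(\xi_j, x_j)$ of earlier rounds, the $x_i$ of the current round are independent with laws $(1 + u_i\psi_i)P_i$. The chain rule and the convexity of the entropy yield
\[ \ent(Q|P) \le \left(\tfrac12 + \oh(\gamma)\right)\sum_i \ee\, u_i^2 \le (1 + \oh(\gamma))\|D\|_2^2. \]
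Since $\ee\, u_i = 0$, we have $\ee_Q x_i^2 = 1$. For $i \neq j$,
\[ \ee_Q x_ix_j = (1-\gamma)\,\ee(u_i\xi_j + \xi_iu_j) + \ee\, u_iu_j. \]
A Taylor expansion in $\psi_j(\xi_j)$ gives $\ee\, u_i\xi_j = T_{ij}\,\ee\chi'(y_i) + \oh(T_{ij}^2)$, and $\ee\chi'(y_i) = 1 + \oh(\|T\|^2)$. The row and column sums of $(T_{ij}^2)$ are at most $\|T\|^2$, so $\|\ee\, u\xi^* - T\| \le C\|T\|^2$.

Next, let $v$ be a unit vector. Changing $\xi_j$ changes $v \cdot u$ by at most
\[ C\Big|\sum_i v_i\chi'(y_i)T_{ij}\Big| + C\sum_i|v_i|T_{ij}^2. \]
The squares of these numbers sum to at most $C\|T\|^2$, so $\|\ee\, uu^*\| \le C\|T\|^2$ by the Efron-Stein inequality. Altogether,
\[ \ee_Q\, xx^* = 1 + (1-\gamma)(T + T^*) + \oh(\|T\|^2) \]
in operator norm. We insert this into~\eqref{eq:gibbs} with $\Phi = [B]$ and average over the labels. Choosing first $\gamma$ and then $c_\alpha$ small gives~\eqref{eq:laplower}.
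\end{proof}

\section{The tilted ensemble}\label{sec:tilt}
For the rest of the paper,
\[ \varepsilon = s^{1/2}N^{-1/3} \to 0, \qquad k = N\varepsilon^3 = s^{3/2} \to \infty. \]
For a Hermitian matrix $M$ of any size, we define
\[ \hat{M} = \frac{M - 2}{\varepsilon^2}, \qquad \mean{M} = \frac{\tr M}{k}, \qquad g_M(w) = \frac{1}{\varepsilon} - \mean{(w - \hat{M})^{-1}}. \]
Note that the trace is normalized by $k$. The event in Theorem~\ref{thm:main} is $\{\hat{H} \le -1\}$, and $g_H(w) = \varepsilon^{-1}(1 + m_N(2 + \varepsilon^2w))$.

To the right of $\lmax(\hat{M})$, the function $g_M$ is increasing and concave. Given a large constant $K$, the smooth maximum is
\beq{eq:fdef} f_M = \min_{w > \lmax(\hat{M})}\left(w - \frac{g_M(w)}{K}\right). \eeq
Its minimizer $b_M$ is determined by $g_M'(b_M) = K$. We set $\nu_M(\eta) = g_M(b_M + \eta)$ for $\eta \geq 0$, so that
\[ 0 \le \nu_M(\eta) - \nu_M(0) \le K\eta. \]
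The subscript is omitted when $M = H$. For $\theta > 0$, the tilted ensemble is
\[ d\qq = \frac{e^{-\theta k^2f}}{Z(\theta)}\, d\pp, \qquad Z(\theta) = \ee\, e^{-\theta k^2f}. \]

For $y \in \{1, 2, 4, \dots\}$ with $\varepsilon\sqrt{y} \le c$, let $\mathcal{E}_y$ be the event of Theorem~\ref{thm:apriori} with $\varepsilon\sqrt{y}$ in place of $\varepsilon$. Then $\pp(\mathcal{E}_y^c) \le e^{-ck^2y^3}$. Let $M$ be $H$ or a minor of size $N-1$. By interlacing, on $\mathcal{E}_y$ we have
\beq{eq:ony} b_M \geq -Cy, \qquad |g_M(iy)| \le C\sqrt{y}, \qquad \mean{|\hat{M} - iy|^{-2}} \le C. \eeq
Comparing $g_M(w)$ with $g_M(iy)$ by the resolvent identity and the Cauchy-Schwarz inequality gives
\beq{eq:greal} |g_M(w)| \le C\sqrt{K}(y + |w|), \qquad w \geq b_M. \eeq
In particular, on $\mathcal{E}_y$ and for large $K$,
\beq{eq:fb} |f - b| \le CK^{-1/2}(y + |b|), \qquad f \geq |b|/2 - Cy. \eeq
If $|a| \le 1$, $0 < \gamma \le 1$ and $\hat{H} \le a$, then~\eqref{eq:ony} also gives $g'(a + \gamma) \le Cy^2/\gamma^2$. Hence, on $\mathcal{E}_y$,
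\beq{eq:blmax} \hat{H} \le a \ \text{ and } \ K \geq Cy^2/\gamma^2 \quad \Longrightarrow \quad b \le a + \gamma. \eeq
None of these constants depends on $K$. Let $U$ be the smallest $y$ for which $\mathcal{E}_y$ occurs, with $U = \infty$ if there is none, and let $\Gamma = U + |b|$.

\begin{lemma}\label{thm:tight} For large $K$ and $N$,
\[ \tfrac12 e^{-C\theta k^2} \le Z(\theta) \le e^{C_\theta k^2}, \qquad \qq(\Gamma > u) \le e^{-\theta k^2u/4} + e^{-cN^2} \quad (u \geq C_\theta), \]
with constants that do not depend on $K$.
\end{lemma}
\begin{proof}
The event $\mathcal{E}_1 \cap \{\hat{H} \le 1\}$ has probability tending to one. On it, $f \le C$ by~\eqref{eq:ony}, \eqref{eq:fb} and~\eqref{eq:blmax}, which gives the lower bound on $Z(\theta)$. By~\eqref{eq:fb},
\[ \ee\left[e^{-\theta k^2f + \theta k^2\Gamma/2};\, U < \infty\right] \le \sum_y e^{C\theta k^2y}\,\pp(U = y) \le e^{C_\theta k^2}. \]
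We always have $f \geq \lmax(\hat{H}) - \varepsilon^{-1} \geq \varepsilon^{-2}(N^{-1}\tr H - 3)$, and $\tr H$ is uniformly sub-Gaussian. Since $\pp(U = \infty) \le e^{-cN^2}$, the Cauchy-Schwarz inequality bounds $\ee[e^{-\theta k^2f};\, U = \infty]$ by $\exp(C_\theta N^2\varepsilon^4 - cN^2)$. The remaining claims follow.
\end{proof}

Until the end of Section~\ref{sec:sce}, we fix $\theta$ and $K$ and let constants depend on them. An event is \emph{negligible} if its $\qq$-probability decays faster than every power of $N$. Since $N = k\varepsilon^{-3}$, a bound $\exp(-ck^a\varepsilon^{-a'})$ with $a, a' > 0$ suffices. We write $X = \oh_*(a)$ if, after $X$ is set to zero on a negligible event, $X/a$ is bounded in $L^p(\qq)$ for every finite $p$. The notation $o_*(a)$ means that these norms tend to zero. Thus $\Gamma = \oh_*(1)$.

We now remove a row. Let $i$ be a uniform index independent of $H$, let $A$ be the minor without row and column $i$, and let $x = (h_{ji})_{j \neq i}$. Conditioning on $A$ always includes conditioning on $i$. Interlacing gives $b_A \le b$. By~\eqref{eq:ony} and~\eqref{eq:greal}, $b_A$, $\nu_A(\eta)$ and $\nu(\eta)$ are $\oh(\Gamma)$ for fixed $\eta \geq 0$. We put
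\[ R_\eta = (b_A + \eta - \hat{A})^{-1}, \qquad \rho = \frac{R_0^2}{Kk}, \qquad q = x^*\rho x. \]
Then $\tr\rho = 1$ and $\mean{R_\eta^2} \le K$. For $w > \lmax(\hat{A})$, the Schur complement
\[ S(w) = 2 + \varepsilon^2w - H_{ii} - \frac{\varepsilon}{k}\, x^*(w - \hat{A})^{-1}x \]
is increasing and concave. It is positive exactly when $w > \lmax(\hat{H})$, and then
\beq{eq:schur} (w - \hat{H})^{-1}_{ii} = \frac{\varepsilon^2}{S(w)}, \qquad g_A(w) - g(w) = \frac{S'(w)}{kS(w)}. \eeq
The definitions give $S'(b_A) = \varepsilon^2 + K\varepsilon q$ and
\beq{eq:sexp} S(b_A + \eta) = 1 + \varepsilon\nu_A(\eta) + \varepsilon^2(b_A + \eta) - \varepsilon\zeta_\eta, \qquad \zeta_\eta = \frac{H_{ii}}{\varepsilon} + \frac{[R_\eta]}{k}. \eeq

Let $P$ be the law of $(x, H_{ii})$ under $\pp$, given $i$. The law of this pair under $\qq$, given $A$, is
\[ dQ_A = \frac{e^{-tY}}{Z_A}\, dP, \qquad t = \theta k\varepsilon, \qquad Y = \frac{k}{\varepsilon}(f - f_A). \]
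Using each of $b$ and $b_A$ as a trial point in~\eqref{eq:fdef} for the other matrix, we obtain
\beq{eq:sandwich} 0 \le \frac{S'(b)}{K\varepsilon S(b)} \le Y \le \frac{q + \varepsilon/K}{S(b_A)}, \eeq
where the upper bound requires $S(b_A) > 0$. We call $A$ \emph{regular} if
\beq{eq:regular} |b_A| + |\nu_A(0)| \le \varepsilon^{-1/10}, \qquad \max_j (R_2)_{jj} \le 2\varepsilon^2. \eeq

\begin{lemma}\label{thm:row} The minor $A$ is regular outside a negligible event. For fixed $\eta > 0$,
\[ Y = \oh_*(1), \quad \zeta_\eta = o_*(1), \quad [R_\eta] = o_*(k), \quad b - b_A = o_*(\varepsilon), \quad \nu(\eta) - \nu_A(\eta) = o_*(\varepsilon), \]
and $S(b_A + \eta) \geq 1/2$ outside a negligible event. The estimate on $\nu$ also holds for $\eta = 0$.
\end{lemma}
\begin{proof}
By Lemma~\ref{thm:tight}, we may assume the first condition in~\eqref{eq:regular}. Under $P$, the variables $q$ and $\sqrt{k}\,\zeta_0$ have uniformly exponential tails by~\eqref{eq:hw}. Hence~\eqref{eq:sexp} and~\eqref{eq:sandwich} give
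\[ Q_A(Y > u) \le P(Y > u) \le Ce^{-cu} + Ce^{-c\sqrt{k}/\varepsilon}, \]
where the first inequality holds because $e^{-tY}$ decreases in $Y$. So $Y \le \sqrt{k}\,\varepsilon^{-1/10}$ outside a negligible event, and $Y = \oh_*(1)$. It also follows that $dQ_A/dP \le 2e^{Ct}$. By~\eqref{eq:hw} and $\|R_\eta\| \le 1/\eta$, every law $Q$ with such a density bound satisfies
\beq{eq:zetatail} Q(|\zeta_\eta| > u) \le C\exp\left(Ck\varepsilon - c_\eta k\min(u, u^2)\right). \eeq
The same holds for $[R_\eta]/k$. This proves the claims on $\zeta_\eta$, $[R_\eta]$ and $S(b_A + \eta)$.

By interlacing, $k(g_A - g)(w) = \int_I (w - \lambda)^{-2}\, d\lambda$ for a set $I \subset (-\infty, \lmax(\hat{H})]$. Moreover, $g'(b) = K$ implies $b - \lmax(\hat{H}) \geq (Kk)^{-1/2}$. Together with~\eqref{eq:schur} and~\eqref{eq:sandwich}, this gives
\beq{eq:gdiff} 0 \le (g_A - g)(w) \le \frac{K\varepsilon Y}{k} \quad (w \geq b), \qquad K - g_A'(b) \le \frac{C\varepsilon Y}{\sqrt{k}}. \eeq
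By~\eqref{eq:ony}, the eigenvalues of $\hat{A}$ at distance more than $|b_A| + U$ from $b_A$ contribute at most $4\mean{|\hat{A} - iU|^{-2}} \le K/2$ to $g_A'(b_A) = K$. The remaining eigenvalues are within distance $C\Gamma$ of $b_A$, and so is $b$. Their contribution shows that
\[ g_A'(b_A) - g_A'(b) \geq c(b - b_A)/\Gamma. \]
Hence $b - b_A \le C\Gamma\varepsilon Y/\sqrt{k}$. This is $o_*(\varepsilon)$, and it is at most one outside a negligible event. The claim on $\nu$ follows from~\eqref{eq:gdiff} and $g_A' \le K$.

Finally, outside a negligible event we have $(b + 1 - \hat{H})^{-1}_{ii} \le \varepsilon^2/S(b_A + 1) \le 2\varepsilon^2$. As $i$ is uniform, a union bound extends this to all diagonal entries. When $b - b_A \le 1$, we conclude that
\[ (R_2)_{jj} \le (b + 1 - \hat{A})^{-1}_{jj} \le (b + 1 - \hat{H})^{-1}_{jj} \le 2\varepsilon^2. \qedhere \]
\end{proof}

\section{The self-consistent equation}\label{sec:sce}
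Without the tilt, the square root edge of the semicircle law corresponds to $g(w)^2 \approx w$. The next theorem identifies the correction.

\begin{theorem}\label{thm:sce} For every fixed $u > 0$, the quantity
\beq{eq:residual} \nu(u)^2 - b - u - \frac{2\theta}{\beta}\left(\frac{1}{u} - \frac{\nu(u) - \nu(0)}{Ku^2}\right) \eeq
tends to zero in $\qq$-probability.
\end{theorem}

The proof compares two bounds on the rescaled entropy
\[ \mathcal{H}_A = \frac{\ent(Q_A|P)}{k\varepsilon^2}. \]
We write $\er$ for the $\qq$-expectation restricted to the event that $A$ is regular, and set
\[ B_\eta = \frac{\theta}{K}R_\eta R_{2\eta}, \qquad L_A(\eta) = \nu_A(\eta)^2 - b_A - \eta. \]
Thus $t\rho = \varepsilon B_0$, $\mean{B_0} = \theta$ and $0 \le B_\eta \le B_0$.

Suppose that $A$ is regular and that $M$ is a real linear combination of finitely many $R_\eta$, with fixed $\eta > 0$ and bounded coefficients. An example is $B_\eta = \frac{\theta}{K\eta}(R_\eta - R_{2\eta})$. Since $R_\eta \le C_\eta R_2$, the matrix $D = \varepsilon M$ satisfies
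\beq{eq:dbounds} \|D\| = \oh(\varepsilon), \quad \|D\|_2^2 = \oh(k\varepsilon^2), \quad \max_j|D_{jj}| = \oh(\varepsilon^3), \quad \sum_jD_{jj}^2 = \oh(k\varepsilon^3). \eeq
If $\tr B = \oh(t)$, letting $\alpha$ tend to zero slowly makes all error terms in Theorem~\ref{thm:quad} of size $o(k\varepsilon^2)$.

\begin{lemma}\label{thm:entropy} For every fixed $\eta > 0$,
\[ \er\left[\mathcal{H}_A + \beta^{-1}\mean{B_0B_\eta}\right] \le \frac{\theta}{K} - 2\theta\,\er\,\nu_A(0) + o(1). \]
\end{lemma}
\begin{proof}
We estimate the two terms in $\ent(Q_A|P) = -t\,\ee_{Q_A}Y - \log Z_A$. Let $\gamma \in (0,1)$ be fixed; the constants called $C$ do not depend on it.

The variable
\[ \pi = \frac{S'(b)}{K\varepsilon S(b)^2} = \frac{N}{Kk}(b - \hat{H})^{-2}_{ii} \]
lies in $[0, N]$, and its average over $i$ is one. By~\eqref{eq:sandwich}, $\pi S(b) \le Y$. Concavity and~\eqref{eq:sandwich} also give
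\[ S(b_A + \gamma) \le S(b) + \gamma S'(b) \le S(b)(1 + \gamma K\varepsilon Y). \]
Therefore $\pi S(b_A + \gamma) \le Y + \gamma K\varepsilon Y^2$. Lemma~\ref{thm:row} now shows that $\pi = \oh_*(1)$, and~\eqref{eq:sexp} yields
\[ Y + \gamma K\varepsilon Y^2 \geq \pi(1 + \varepsilon\nu(0)) + o_*(\varepsilon). \]
We take expectations outside a negligible event that contains $\{|\nu(0)| > 1/\varepsilon\}$. Since $\nu(0)$ does not depend on $i$ and $Y \geq 0$, we obtain
\beq{eq:ylower} \er\, Y \geq 1 + \varepsilon\left(\er\,\nu_A(0) - C\gamma - o(1)\right). \eeq

Next, fix a regular $A$ and put $t' = t(1 - \varepsilon\nu_A(0)) = t(1 + o(1))$. Let $Q'$ be the law with density proportional to $e^{-t'q}$ with respect to $P$. By Jensen's inequality this density is at most $e^{t'}$, so~\eqref{eq:zetatail} applies to $Q'$. Also, $q$ is stochastically smaller under $Q'$ than under $P$. Hence the event $\mathcal{G} = \{q + |\zeta_\gamma| \le \varepsilon^{-1/10}\}$ has $Q'$-probability $1 - o(\varepsilon^2)$. By concavity,
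\[ S(b_A) \geq S(b_A + \gamma) - \gamma S'(b_A) \geq 1 + \varepsilon\left(\nu_A(0) + \varepsilon b_A - \zeta_\gamma - \gamma Kq\right). \]
On $\mathcal{G}$, the upper bound in~\eqref{eq:sandwich} thus gives
\[ tY \le t'q + t\varepsilon\left(1/K + q|\zeta_\gamma| + \gamma Kq^2 + o(1)\right). \]
We restrict the integral defining $Z_A$ to $\mathcal{G}$ and apply Jensen's inequality under $Q'(\cdot\,|\,\mathcal{G})$. The result is
\[ -\log Z_A \le -\log \ee_P\, e^{-t'q} + t\varepsilon\left(1/K + C\gamma + o(1)\right). \]
Now we apply~\eqref{eq:laplower} with $B = t'\rho$ and $D = \varepsilon B_\eta$. Uniformly in regular $A$,
\[ -\log Z_A \le t + k\varepsilon^2\left(\frac{\theta}{K} - \theta\nu_A(0) - \beta^{-1}\mean{2B_0B_\eta - B_\eta^2} + C\gamma + o(1)\right). \]
We combine this with~\eqref{eq:ylower}, use $B_\eta^2 \le B_0B_\eta$, and let $\gamma \to 0$.
\end{proof}

\begin{lemma}\label{thm:identity} Let $\varphi$ be a fixed bounded Lipschitz function of $(b, \nu(0), \nu(u))$, and let $\varphi_A$ be the same function of $(b_A, \nu_A(0), \nu_A(u))$. For every fixed $\eta > 0$,
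\[ -\frac{1}{k\varepsilon}\,\er\left(\varphi_A[R_\eta]\right) = \er\left(\varphi_AL_A(\eta)\right) + o(1). \]
\end{lemma}
\begin{proof}
By~\eqref{eq:schur}, the average over $i$ of
\[ \Delta = \frac{1}{S(b + \eta)} - 1 + \varepsilon\nu(\eta) \]
vanishes, and $|\Delta| \le (\eta\varepsilon^2)^{-1}$. In particular, $\ee_\qq\,\varphi\Delta = 0$.

By concavity, $S'(b_A + \eta)$ is bounded by the difference quotient between $b_A + \eta/2$ and $b_A + \eta$, which is $\oh_*(\varepsilon)$ by~\eqref{eq:sexp}. Lemma~\ref{thm:row} therefore gives
\[ S(b + \eta) = 1 + \varepsilon\nu(\eta) + \varepsilon^2(b_A + \eta) - \varepsilon\zeta_\eta + o_*(\varepsilon^2). \]
This is at least $1/2$ outside a negligible event, so we can expand the reciprocal:
\[ \Delta = H_{ii} + \frac{\varepsilon}{k}[R_\eta] + \varepsilon^2L_A(\eta) + o_*(\varepsilon^2). \]

Lemma~\ref{thm:tight} implies $\ent(\qq|\pp) \le \log(Z(2\theta)/Z(\theta)^2) \le Ck^2$. By~\eqref{eq:gibbs}, the sub-Gaussian variables $h_{ii}$ and $\tr H$ have second moments $\oh(k^2)$ under $\qq$. Thus negligible events can be ignored in the first term, and
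\[ \ee_\qq\,\varphi H_{ii} = N^{-1}\ee_\qq\,\varphi\,\tr H = \oh(\varepsilon^3). \]
In the next two terms we may replace $\varphi$ by $\varphi_A$, since $\varphi - \varphi_A = o_*(\varepsilon)$ and $[R_\eta] = o_*(k)$. Negligible events do not affect the resulting $\er$-expectations, by~\eqref{eq:regular} and~\eqref{eq:zetatail}. It remains to divide by $\varepsilon^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sce}]
Let $\eta, r \in (0,1)$; the constants called $C$ do not depend on them. We first check that $B_\eta$ carries almost all of the trace of $B_0$. At an eigenvalue of $\hat{A}$ at distance $d$ from $b_A$, we have $B_0 - B_\eta \le 3\sqrt{\eta}\,B_0$ if $d \geq \sqrt{\eta}$, and $B_\eta \geq \theta/(6K\eta)$ otherwise. Since $\mathcal{H}_A \geq 0$, Lemma~\ref{thm:entropy} gives
\beq{eq:defect} \er\mean{B_0 - B_\eta} \le 3\theta\sqrt{\eta} + C\eta\,\er\mean{B_0B_\eta} \le C\sqrt{\eta} + o(1). \eeq

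Take $\varphi$ as in Lemma~\ref{thm:identity} with $|\varphi| \le 1$, and let $M = B_\eta + r\varphi_AR_u$. By~\eqref{eq:gibbs}, \eqref{eq:lapupper} and~\eqref{eq:dbounds},
\beq{eq:entlower} \er\,\mathcal{H}_A \geq -\frac{\er[M]}{k\varepsilon} - \beta^{-1}\er\mean{M^2} - o(1). \eeq
We have $\nu_A(2\eta) - \nu_A(\eta) = K\eta\mean{B_\eta}/\theta$. Lemma~\ref{thm:identity} with a constant test function therefore shows that
\begin{align*} -\frac{\er[B_\eta]}{k\varepsilon} &= \frac{\theta}{K\eta}\,\er\left(L_A(\eta) - L_A(2\eta)\right) + o(1) \\
&= \frac{\theta}{K} - \er\left((\nu_A(\eta) + \nu_A(2\eta))\mean{B_\eta}\right) + o(1) \\
&\geq \frac{\theta}{K} - 2\theta\,\er\,\nu_A(0) - C\eta^{1/4} - o(1). \end{align*}
The last step uses~\eqref{eq:defect}, the bound $0 \le \mean{B_0 - B_\eta} \le \theta$, and the Cauchy-Schwarz inequality. Moreover,
\[ \mean{M^2} \le \mean{B_0B_\eta} + 2r\varphi_A\mean{B_0R_u} + \frac{2}{u}\mean{B_0 - B_\eta} + Kr^2. \]
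We insert these estimates into~\eqref{eq:entlower}, apply Lemma~\ref{thm:identity} to $\varphi_A[R_u]$, and compare with Lemma~\ref{thm:entropy}. The leading terms cancel, and we are left with
\[ r\,\er\left(\varphi_A\mathcal{R}_A\right) \le Kr^2 + C\eta^{1/4} + o(1), \qquad \mathcal{R}_A = L_A(u) - \frac{2}{\beta}\mean{B_0R_u}. \]
Letting $N \to \infty$, $\eta \to 0$ and $r \to 0$, in this order, gives $\limsup_N \er(\varphi_A\mathcal{R}_A) \le 0$.

By partial fractions,
\[ \mean{B_0R_u} = \theta\left(\frac{1}{u} - \frac{\nu_A(u) - \nu_A(0)}{Ku^2}\right). \]
So $\mathcal{R}_A$ is the polynomial~\eqref{eq:residual}, evaluated at the tight variables $(b_A, \nu_A(0), \nu_A(u))$. We choose $\varphi$ to be a positive multiple of this polynomial times a nonnegative smooth cutoff of compact support. It follows that $\mathcal{R}_A \to 0$ in probability, and Lemma~\ref{thm:row} lets us replace $A$ by $H$.
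\end{proof}

\section{Proof of the tail asymptotics}\label{sec:proof}
For large $K$, the self-consistent equation determines the position of the edge. Let $a(\theta) = \sqrt{8\theta/\beta}$.

\begin{lemma}\label{thm:wall} For all $\theta, \gamma > 0$,
\[ \lim_{K \to \infty}\limsup_{N \to \infty}\,\qq\left(|b + a(\theta)| + |f - b| > \gamma\right) = 0. \]
\end{lemma}
\begin{proof}
Suppose not. Then there are $K_j, N_j \to \infty$ along which this probability stays bounded away from zero. By Theorem~\ref{thm:sce}, we can choose $N_j$ so large that~\eqref{eq:residual} tends to zero in probability along this sequence, for every rational $u > 0$.

By Lemma~\ref{thm:tight}, $\Gamma$ is tight along the sequence. Hence $f - b$ and $(\nu(u) - \nu(0))/K$ tend to zero in probability, by~\eqref{eq:greal} and~\eqref{eq:fb}. It follows from~\eqref{eq:residual} that each $\nu(u)$ is tight as well. Any joint subsequential limit of $b$ and these $\nu(u)$ almost surely satisfies
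\[ \nu(u)^2 = b + u + \frac{2\theta}{\beta u} \]
for all rational $u > 0$.

The limit $\nu$ is nondecreasing and concave, so it extends continuously to $(0, \infty)$. Its square diverges at both ends of this interval. Thus $\nu$ increases from $-\infty$ to $+\infty$ and has a zero. The minimum of the right side, which is $b + a(\theta)$, must then vanish. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In this proof, $o(1)$ refers to the limit $N \to \infty$ followed by $K \to \infty$. Let $\Lambda(\theta) = k^{-2}\log Z(\theta)$. We have $Z(\theta')/Z(\theta) = \ee_\qq\, e^{-(\theta' - \theta)k^2f}$, so Lemma~\ref{thm:wall} gives
\[ \Lambda(\theta') - \Lambda(\theta) \geq (\theta' - \theta)a(\theta) - o(1) \]
for all $\theta, \theta' > 0$. We apply this in both directions to adjacent points of a fine partition of $[\theta_0, \theta]$ and obtain
\[ \Lambda(\theta) - \Lambda(\theta_0) = \int_{\theta_0}^\theta a(\vartheta)\, d\vartheta + o(1). \]
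For $\theta_0 \le 1$, Lemma~\ref{thm:tight} and $Z(\theta_0) \le Z(1)^{\theta_0}$ show that $|\Lambda(\theta_0)| \le C\theta_0 + o(1)$. Letting $\theta_0 \to 0$, we find
\beq{eq:freeenergy} \Lambda\left(\frac{\beta a^2}{8}\right) = \frac{\beta a^3}{12} + o(1), \qquad a > 0. \eeq

For the lower bound, fix $\gamma \in (0,1)$ and take $a = 1 + \gamma$ and $\theta = \beta a^2/8$. For large $K$ and $N$, the event $\{|b + a| + |f - b| \le \gamma\}$ has $\qq$-probability at least $1/2$. On this event, $\lmax(\hat{H}) < b \le -1$ and $f \geq -a - \gamma$. Therefore
\[ \pp(\hat{H} \le -1) \geq \tfrac12 Z(\theta)e^{-\theta k^2(a + \gamma)} = \exp\left(-k^2\left(\frac{\beta}{24} + \oh(\gamma) + o(1)\right)\right). \]

For the upper bound, take $\theta = \beta/8$ and fix $y$ so large that $\pp(\mathcal{E}_y^c) \le e^{-k^2}$. For large $K$, the bounds~\eqref{eq:ony}, \eqref{eq:fb} and~\eqref{eq:blmax} give $f \le -1 + 2\gamma$ on $\mathcal{E}_y \cap \{\hat{H} \le -1\}$. By Markov's inequality and~\eqref{eq:freeenergy},
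\[ \pp(\hat{H} \le -1) \le e^{-k^2} + Z(\theta)e^{-\theta k^2(1 - 2\gamma)} = \exp\left(-k^2\left(\frac{\beta}{24} + \oh(\gamma) + o(1)\right)\right). \]
The probability on the left depends on neither $K$ nor $\gamma$. Since $k^2 = s^3$, the theorem follows.
\end{proof}

\end{document}
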